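\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\def\eps{\varepsilon}
\def\d{\,{\rm d}}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Hydrodynamics of Asymmetric Exclusion with\\ General In- and Outflow Mechanisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-scale effect of general in- and outflow mechanisms on the asymmetric simple exclusion process. Near each end of the lattice, particles may be created, removed and rearranged at arbitrary rates that depend on the local configuration. We assume neither monotonicity, nor small rates, nor knowledge of an invariant measure. We prove that every such mechanism acts as a reservoir with a single effective density. On the Euler scale the particle density converges to the entropy solution of Burgers' equation with the corresponding boundary conditions of Bardos, le Roux and N\'ed\'elec, and the stationary states obey the classical diagram with three phases. This includes the hydrodynamic limit of the standard open exclusion process for all values of its four boundary rates. On the half-line we obtain a strong law for the current and convergence to a unique low-density state.
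\end{abstract}

\section{Introduction}

The flow of crowded particles through a channel is governed to a large extent by its entrance and its exit. For the asymmetric simple exclusion process (ASEP) the two ends select an influx-limited, an outflux-limited or a maximal current phase (cf.\ \cite{Lig75,Krug,DEHP}). The standard theory of these transitions \cite{Krug,PS} describes each end by one number, the density of an effective reservoir. An actual entrance, however, may have a gate, a waiting area, or a rate that reacts to the crowd in front of it. It is not clear that one number can describe such a mechanism. If it can, then the particle density should converge on the Euler scale to the entropy solution of
\begin{equation}\label{eq:burgers}
\partial_t\rho+\partial_x f(\rho)=0,\qquad f(\rho)=\rho(1-\rho),\qquad 0<x<1,\ t>0,
\end{equation}
whose traces satisfy, for almost every $t$,
\begin{equation}\label{eq:bln}
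\rho(0+,t)\in\{\lambda_-\}\cup[1-\lambda_-,1],\qquad
\rho(1-,t)\in[0,\lambda_+]\cup\{1-\lambda_+\}.
\end{equation}
Here $\lambda_-,\lambda_+\in[0,\frac12]$ should depend only on the left and on the right mechanism, respectively. The relations \eqref{eq:bln} are the boundary conditions of Bardos, le Roux and N\'ed\'elec \cite{BLN} for the data $\lambda_-$ and $1-\lambda_+$.

Without boundaries, the limit \eqref{eq:burgers} is due to Rezakhanlou \cite{Rez}. Bahadoran \cite{Bah} obtained \eqref{eq:burgers}--\eqref{eq:bln} for reservoirs that imitate the bulk dynamics at a prescribed density. If the bulk rates are $p$ and $q$, this means that particles enter the first site at rate $pk$ and leave it at rate $q(1-k)$ for some $k\in[0,1]$, as in Liggett's work \cite{Lig75}. Xu treated reservoirs that are weakened with the system size or act only against the drift \cite{Xu1}, and reservoirs that are accelerated together with the symmetric part of the dynamics \cite{Xu2}; see \cite{DMOX} for the quasi-static scale. For general constant in- and outflow rates the stationary state is well understood through exact formulas (cf.\ \cite{USW,SY}), but to our knowledge the hydrodynamic limit has remained open even in this case. Less is known if the rates depend on the configuration. Whether such a mechanism acts like an ordinary reservoir is discussed in Gro{\ss}kinsky's thesis \cite{Gro}. Sonigo \cite{Son} proved a law of large numbers for the current on the half-line, for total asymmetry and an attractive entry rule with small rates. For the symmetric process see \cite{ELX}.

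We prove \eqref{eq:burgers}--\eqref{eq:bln} for every local boundary mechanism added to the nearest-neighbour ASEP (Theorem \ref{thm:hydro}), and we deduce the stationary phase diagram (Theorem \ref{thm:phases}). Mechanisms with finitely many hidden states are included under a mild accessibility condition. The central fact is that a stationary state on the half-line with density below $\frac12$ carries the largest current that the mechanism can sustain (Theorem \ref{thm:density}). We also extend Sonigo's law of large numbers, and the low-density part of Liggett's ergodic theorem, to general mechanisms (Theorem \ref{thm:ergodic}).

One step of our proof resembles the way in which Burger and Pietschmann \cite{BP} identify the phases of a drift-diffusion equation with size exclusion and Robin conditions. They do not need to solve the equation. They use that the stationary flux is constant and compare with constant states. In particular, a profile that passes from above $\frac12$ to below $\frac12$ must carry at least the flux $f(\frac12)$ \cite[Theorem 4.3]{BP}. We use a similar microscopic bound, at a general level, for an auxiliary process whose entrance is always occupied. That process carries more current than a given low-density state. Its surplus particles form a growing buffer between the boundary and any distant disturbance. Hence a low-density state, once it has formed near the boundary by chance, survives forever with positive probability. This excludes any stationary state with a larger current. Since the buffer keeps all discrepancies away from the boundary, the mechanism need not be monotone.

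Three further ideas are borrowed. The control of priorities among second class particles by a reversible blocking measure goes back to Ferrari, Kipnis and Saada \cite{FKS}; see also \cite{BalSep}. Limits of monotone dynamics are identified as viscosity solutions in the manner of \cite{BarSou}. The observation that very few test functions characterise a flux-limited boundary is due to Imbert and Monneau \cite{IM}.

Section \ref{sec:model} introduces the boundary mechanisms. Section \ref{sec:basic} collects properties of the bulk dynamics and of stationary states. In Section \ref{sec:half} we analyse a single boundary. Section \ref{sec:interval} contains the hydrodynamic limit, the phase diagram and explicit formulas for constant rates.

\section{Modelling}\label{sec:model}

The sites form one of the sets $\{1,\dots,N\}$, $\NN=\{1,2,\dots\}$ or $\ZZ$, and $\eta_x\in\{0,1\}$ is the occupation number of site $x$. Bond $x$ joins the sites $x$ and $x+1$. A particle jumps to a vacant right neighbour at rate $p$ and to a vacant left neighbour at rate $q$, where $p>q\ge0$. We choose the unit of time so that $p-q=1$.

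\subsection{Inflow Devices}

An \emph{inflow device} consists of a finite set $S$ of internal states and of rates $b(a,a')\ge0$ for $a\ne a'$ in $S\times\{0,1\}$. If $\sigma$ denotes the internal state, the pair $(\sigma,\eta_1)$ jumps from $a$ to $a'$ at rate $b(a,a')$. We make one assumption throughout.

\begin{assumption}
(A) There is $\sigma_*\in S$ such that $(\sigma_*,0)$ can be reached from every element of $S\times\{0,1\}$ by transitions with $b(a,a')>0$ and transitions $(\sigma,1)\to(\sigma,0)$.
\end{assumption}

The transitions of the second kind represent a jump from site $1$ into the bulk. Assumption (A) always holds if $S$ is a single point. More generally, add to the exclusion dynamics \emph{any} transitions between configurations of the first $R$ sites. If we regard the first $R-1$ sites as the internal state and renumber the others, we obtain a device. It satisfies (A), because jumps to the right can empty these sites. For devices with hidden states some assumption is necessary: two internal states that never change and have different entry rates can produce two different limits.

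The \emph{half-line process} is the resulting Feller process on $S\times\{0,1\}^\NN$. We write $\mathcal L$ for its generator and $\mathcal I$ for the set of its stationary measures. We use the following standard facts \cite[Chapter I]{Lig85}. A probability measure $\nu$ lies in $\mathcal I$ if and only if $\int\mathcal LF\d\nu=0$ for all local $F$. The set $\mathcal I$ is nonempty, compact and convex, and its elements are mixtures of its extreme points. The latter define processes that are ergodic in time, and we call them \emph{ergodic}.

The current of $\nu\in\mathcal I$ and the \emph{capacity} of the device are
\begin{equation}\label{eq:capacity}
j(\nu)=\int\big(p\,\eta_1(1-\eta_2)-q\,\eta_2(1-\eta_1)\big)\d\nu,\qquad J=\max_{\nu\in\mathcal I}j(\nu).
\end{equation}
The maximum is attained at an ergodic measure. Proposition \ref{prop:dich} will show that $0\le J\le\frac14$. The \emph{effective density} is then the number $\lambda\in[0,\frac12]$ with $f(\lambda)=J$. By the density and the upper density of a state we mean the limit and the upper limit of $n^{-1}\sum_{x=1}^n\eta_x$.

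\subsection{Outflow Devices}

The transformation $\tilde\eta_x=1-\eta_{N+1-x}$ preserves the bulk dynamics and interchanges the two ends. An \emph{outflow device} at site $N$ is, by definition, an inflow device for $\tilde\eta$ that satisfies (A). The \emph{interval process} on $\{1,\dots,N\}$ has one device at each end, both independent of $N$. We write $J_-,\lambda_-$ for the capacity and the effective density of the left device. We write $J_+,\lambda_+$ for those of the right device, viewed as an inflow device for $\tilde\eta$.

\section{Basic Properties}\label{sec:basic}

We construct all processes from independent Poisson clocks. Each bond of $\ZZ$ has a right clock of rate $p$ and a left clock of rate $q$. A ring moves a particle across the bond in the corresponding direction, if this is possible. Each device transition has its own clock. Unless stated otherwise, different processes use the same clocks. In a bounded time interval infinitely many bonds are silent, so we may argue by induction over rings.

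Let $Q(t)$ be the net number of jumps across bond $1$ up to time $t$, with $Q(0)=0$. The \emph{height function} is defined by $h_1(t)=Q(t)$ and $h_{x-1}-h_x=\eta_x$. An inflow device changes only $h_0$. A right ring and a left ring of bond $x$ replace $h_x$ by
\[
\min\{h_{x-1},h_{x+1}+1\}\qquad\text{and}\qquad\max\{h_{x-1}-1,h_{x+1}\},
\]
respectively. Hence the difference $d$ of two height functions obeys a maximum principle. A ring of bond $x$ changes $d_x$ by at most one, and afterwards
\begin{equation}\label{eq:max}
\min\{d_{x-1},d_{x+1}\}\le d_x\le\max\{d_{x-1},d_{x+1}\}.
\end{equation}

The role of the constant states is played by the stationary processes $\zeta^k$ on $\ZZ$ with Bernoulli product law of density $k\in[0,1]$. They are ergodic \cite{Lig76}. Like any stationary process, they can be defined together with the clocks for all $t\in\RR$. Their heights $\bar h^k$ satisfy, almost surely and locally uniformly,
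\begin{equation}\label{eq:plane}
N^{-1}\bar h^k_{\lfloor Nx\rfloor}(Nt)\to\ell_k(x,t):=f(k)t-kx.
\end{equation}
For $x=0$ this is the ergodic theorem. For rational $(x,t)$ it then follows from Hoeffding's inequality and the Borel--Cantelli lemma. It is locally uniform because heights have bounded increments in space, and because almost surely bond $\lfloor Nx\rfloor$ rings $(p+q)N(t-s)+o(N)$ times in $[Ns,Nt]$, locally uniformly in $x,s,t$.

\subsection{Limits in the Bulk}

Let $I=[0,1]$ or $I=[0,\infty)$. A \emph{bulk solution} is a Lipschitz function $u$ on the product of $I$ and a time interval that satisfies $-1\le\partial_xu\le0$ and is a viscosity solution of $\partial_tu=f(-\partial_xu)$ in the interior.

\begin{lemma}\label{lem:bulk}
For almost every realisation of the bulk clocks the following holds. Let $h^N$ be the height functions of any trajectories on $\{1,\dots,N\}$, or on $\NN$, that obey these clocks for $t\ge0$, or for $t\in\RR$. Put
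\[
u_N(x,t)=N^{-1}h^N_{\lfloor Nx\rfloor}(Nt).
\]
Then every subsequence of $(u_N)$ has a locally uniformly convergent subsequence, and every limit is a bulk solution.
\end{lemma}

\begin{proof}
Compactness and the Lipschitz bounds follow from the bounds on increments just mentioned. Let $u$ be a limit, $V=2(p+q)$, and $d=h^N-\bar h^k$. By \eqref{eq:max}, $d_y$ can fall below a given level only at a ring of bond $y$, and only if a neighbour is already below this level. To travel a distance $VrN$, such a fall needs successive rings of that many consecutive bonds. The probability that this is possible within time $rN$ is exponentially small in $N$. The same applies to rises above a level. The Borel--Cantelli lemma and \eqref{eq:plane} therefore give
\begin{equation}\label{eq:cone}
\min_{|y-x|\le Vr}(u-\ell_k)(y,t-r)\le(u-\ell_k)(x,t)\le\max_{|y-x|\le Vr}(u-\ell_k)(y,t-r)
\end{equation}
whenever these points are interior. This holds first for rational $k,x,t,r$, outside a null set that does not depend on $h^N$, and then for all values by continuity.

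Suppose that $\varphi$ is smooth and $u-\varphi$ has a local minimum at an interior point $(x,t)$. Then $k=-\partial_x\varphi(x,t)\in[0,1]$. The left-hand side of \eqref{eq:cone} is at least
$(u-\ell_k)(x,t)-r(\partial_t\varphi(x,t)-f(k))+o(r)$. Hence $\partial_t\varphi(x,t)\ge f(k)$. Local maxima are treated in the same way.
\end{proof}

For $t\ge0$ let $c(x,t)=\max_{k\in[0,1]}\ell_k(x,t)$. This function is subadditive. For $t>0$ the maximum is attained only at the point of $[0,1]$ closest to $\frac12(1-x/t)$, and this point equals $-\partial_xc(x,t)$. In particular $c(x,t)=(t-x)^2/(4t)$ for $|x|\le t$. For $x\ge0$ and $0\le\kappa\le\frac12$ we have
\begin{equation}\label{eq:inf}
\inf_{\tau\ge0}\big(c(x,\tau)-f(\kappa)\tau\big)=-\kappa x,\qquad
\inf_{\tau\ge0}\big(c(-x,\tau)-f(\kappa)\tau\big)=(1-\kappa)x.
\end{equation}
Indeed $c\ge\ell_\kappa$ and $c\ge\ell_{1-\kappa}$, and we may take $\tau=x/(1-2\kappa)$, or $\tau\to\infty$ if $\kappa=\frac12$.

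\begin{lemma}\label{lem:HL}
A bulk solution on $I\times[s_0,s_1]$ satisfies $0\le\partial_tu\le\frac14$ and
\begin{equation}\label{eq:sub}
u(x,t)\le u(y,s)+c(x-y,t-s)\qquad\text{for all }x,y\in I,\ s\le t.
\end{equation}
If $x\notin\partial I$ and $t>s_0$, equality holds for some $(y,s)$ with $|x-y|\le t-s$ and with $s=s_0$ or $y\in\partial I$. We call such a point a foot of $(x,t)$.
\end{lemma}

\begin{proof}
Viscosity solutions are unique in cones of dependence \cite{CL}, and $|f'|\le1$ on $[0,1]$. So on each triangle with base in $I\times\{s\}$ and sides of slope $\pm1$, $u$ is given by the Hopf--Lax formula \cite[Section 10.3]{Evans}:
\begin{equation}\label{eq:HL}
u(x,t)=\min_{|y-x|\le r}\big(u(y,t-r)+c(x-y,r)\big)\qquad\text{if }[x-r,x+r]\subset I,\ t-r\ge s_0.
\end{equation}
The bounds on $\partial_tu$ follow from $c(x-y,r)\ge(y-x)^+$ and $c(0,r)=r/4$. Iterating \eqref{eq:HL} along a segment, and using continuity at $\partial I$, gives \eqref{eq:sub} for $|x-y|\le t-s$. The bounds on $\partial_xu$ extend it to all $x,y$. Finally, pass repeatedly to a minimiser in \eqref{eq:HL}, always with the largest permitted $r$. These points converge to a point $(y,s)$ with $|x-y|\le t-s$ and with $s=s_0$ or $y\in\partial I$. Subadditivity of $c$ gives the reverse of \eqref{eq:sub} at this point.
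\end{proof}

\subsection{Densities of Stationary States}

\begin{prop}\label{prop:dich}
Let $\nu\in\mathcal I$ be ergodic. Then $j(\nu)=f(\kappa)$ for some $\kappa\in[0,\frac12]$. Either $\nu$-almost every state has density $\kappa$, or $\nu$-almost every state has density $1-\kappa$.
\end{prop}

\begin{proof}
Run the stationary process for $t\in\RR$. Almost surely $Q(t)/t\to j(\nu)$ as $t\to\pm\infty$. We apply Lemma \ref{lem:bulk} to this single trajectory. Every limit $v$ is a bulk solution on $[0,\infty)\times\RR$ with $v(0,t)=j(\nu)t$. Thus $j(\nu)=f(\kappa)$ for some $\kappa\in[0,\frac12]$. Using \eqref{eq:sub} between $(x,t)$ and $(0,t\mp\tau)$, and then \eqref{eq:inf}, we find
\begin{equation}\label{eq:between}
\ell_{1-\kappa}\le v\le\ell_\kappa .
\end{equation}
Hence all limit points of $g(n)=n^{-1}\sum_{x=1}^n\eta_x(0)$ lie in $[\kappa,1-\kappa]$. We may assume $\kappa<\frac12$.

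\textbf{An excess of mass extends to the right:} We claim that, for $x_0>0$,
\begin{equation}\label{eq:excess}
v(x_0,0)<-\kappa x_0\quad\Longrightarrow\quad v(x,0)\le v(x_0,0)-(1-\kappa)(x-x_0)\ \text{ for all }x\ge0.
\end{equation}
Take $s_0=-\tau$ in Lemma \ref{lem:HL}. A foot of $(x_0,0)$ cannot lie on $\{x=0\}$, since $c\ge\ell_\kappa$. Therefore
\[
v(x_0,0)=v(y_\tau,-\tau)+c(x_0-y_\tau,\tau)\qquad\text{with }|x_0-y_\tau|\le\tau .
\]
Along a sequence $\tau\to\infty$ we have $(x_0-y_\tau)/\tau\to z$. Dividing by $\tau$ and using the lower bound in \eqref{eq:between} gives $c(z,1)\le\ell_{1-\kappa}(z,1)$. So the maximum defining $c(z,1)$ is attained at $1-\kappa$. By \eqref{eq:sub},
\[
v(x,0)-v(x_0,0)\le c(x-y_\tau,\tau)-c(x_0-y_\tau,\tau)\to-(1-\kappa)(x-x_0).
\]

\textbf{Convergence of $g$:} Suppose that $\kappa<m<\limsup g$, so that $m<1-\kappa$. For large $n$, the inequality $g(n)\ge m$ implies $g(n')\ge m$ for $2n\le n'\le4n$. Otherwise some limit would satisfy $v(1,0)\le-m$ and $v(x,0)\ge-mx$ for an $x\in[2,4]$, contrary to \eqref{eq:excess}. By iteration, $\liminf g\ge m$. Then every limit $v$ satisfies the hypothesis of \eqref{eq:excess} for every $x_0>0$. Letting $x_0\to0$ gives $v(1,0)\le-(1-\kappa)$, and hence $g\to1-\kappa$.

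Thus almost surely $g\to\kappa$ or $g\to1-\kappa$. The density does not change in finite time, so it is almost surely constant by ergodicity.
\end{proof}

\section{Flow Characteristics of a Single Boundary}\label{sec:half}

We begin with the microscopic counterpart of the flux bound in \cite[Theorem 4.3]{BP}. A profile that starts above the level $k$ and ends below it carries at least the current $f(k)$.

\begin{lemma}\label{lem:cross}
Let $\omega$ be the process on $\NN$ that obeys the bulk clocks and in which site $1$ is refilled instantly, so that $\omega_1\equiv1$. If $\omega(0)$ has upper density less than $k\le1$, then almost surely $\liminf_{t\to\infty}Q^\omega(t)/t\ge f(k)$.
\end{lemma}

\begin{proof}
Let $d=h^\omega-\bar h^k$. Then $d_x(0)\to+\infty$ as $x\to\infty$, and $d_0-d_1=1-\zeta^k_1\ge0$ at all times. By \eqref{eq:max}, $\inf_{x\ge1}d_x$ never decreases. Hence $d_1$ is bounded from below, and \eqref{eq:plane} gives the claim.
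\end{proof}

\subsection{Persistence of Low Densities}

The \emph{pattern} of length $K$ of a state is $(\sigma,\eta_1,\dots,\eta_K)$. Given a pattern $P$ of length $K$, an integer $K'>K$ and $\rho_1\in(0,1)$, let $\mathcal T(P,K',\rho_1)$ be the set of states with pattern $P$ such that
\[
\eta_x=0\ \text{ for }K<x\le K',\qquad\sum_{K<y\le x}\eta_y\le\rho_1x\ \text{ for }x>K'.
\]

\begin{lemma}\label{lem:nucleus}
Let $\nu\in\mathcal I$ be ergodic with density $\kappa<\frac12$, and let $\kappa<\rho_1<1-\kappa$. Then there are $\vartheta>0$, a pattern $P$ with $\nu(P)>0$ and an integer $K'$ such that the following holds with probability at least $\frac12$. All processes started in $\mathcal T=\mathcal T(P,K',\rho_1)$ have, at every time $t\ge0$, the same internal state and the same occupation numbers on $[1,2+\vartheta t]$. Moreover they satisfy $Q(t)/t\to f(\kappa)$.
\end{lemma}

\begin{proof}
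Let $(\sigma,\eta)$ be the process started from $\nu$. Almost surely $Q^\eta(t)/t\to f(\kappa)$. Fix $\rho_1<\rho_2<k<1-\kappa$ and put $\vartheta=(f(k)-f(\kappa))/3>0$. By filling site $1$ and a suitable fixed fraction of the holes of $\eta(0)$ we obtain a configuration $\omega(0)\ge\eta(0)$ of density $\rho_2$. Let it evolve as in Lemma \ref{lem:cross}. Then
\begin{equation}\label{eq:surplus}
\inf_{t\ge0}\big(Q^\omega(t)-Q^\eta(t)-2\vartheta t\big)>-\infty\qquad\text{almost surely.}
\end{equation}
For $K\ge2$, to be chosen below, let $(\sigma^-,\eta^-)$ be the half-line process that starts with the same pattern of length $K$ as $(\sigma,\eta)$ and with no particles beyond $K$. Bulk rings preserve the sitewise order and $\omega_1\equiv1$. Hence $\eta^-\le\omega$ at all times.

\textbf{Labels and colours:} We say that a site $x\ge2$ holds a \emph{surplus particle} if $\omega_x=1$ and $\eta^-_x=0$. Surplus particles move by nearest-neighbour steps, and they appear and disappear only at site $2$. We label them from left to right by consecutive integers. Label $1$ is given to the first one beyond $K$ at time $0$. A particle keeps its label, and one that appears at site $2$ receives the next lower label. The smallest label present at time $t$ is then $1-n(t)$, where
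\begin{equation}\label{eq:n}
n(t)=\sum_{x=2}^K\big(\omega_x(0)-\eta_x(0)\big)+Q^\omega(t)-Q^{\eta^-}(t).
\end{equation}
Each label $i\in\ZZ$ carries a variable $\chi_i\in\{0,1\}$, and we call it \emph{coloured} if $\chi_i=1$. Initially the labels $i\ge1$ are coloured. Suppose that the labels $i$ and $i+1$ occupy adjacent sites and that the bond between them rings. We then let the ring act on $(\chi_i,\chi_{i+1})$ by the exclusion rule. Colours do not change in any other way.

These rings have no effect on $(\sigma^-,\eta^-,\omega)$. We could draw them from an independent family of clocks without changing the joint law of $(\sigma^-,\eta^-,\omega,\chi)$. So, given the trajectory of $(\sigma^-,\eta^-,\omega)$, the process $\chi$ is an ASEP on $\ZZ$ in which each bond is switched on during a prescribed set of times.

If $q=0$, then $\chi$ never moves. If $q>0$, put $\theta=q/p<1$ and let $\mu$ be the product measure with $\mu(\chi_i=1)=(1+\theta^i)^{-1}$. It is reversible for the dynamics of each single bond, and it gives mass $c_0>0$ to the initial colouring. The law of $\chi(t)$ is therefore at most $\mu/c_0$ for every $t$. For $i\le-1$, the expected number of times that label $i$ becomes coloured during $[0,|i|/\vartheta]$ is thus at most $(p+q)\theta^{|i|-1}|i|/(c_0\vartheta)$. This is summable. Hence there is $i_0\ge1$, independent of $K$, such that
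\begin{equation}\label{eq:E1}
\text{at every time $t$, all coloured labels exceed }-i_0-\vartheta t
\end{equation}
with probability at least $\frac56$.

\textbf{Choice of $K$ and $K'$:} The processes $\eta$ and $\omega$ do not depend on $K$, and the sum in \eqref{eq:n} tends to infinity with $K$. By \eqref{eq:surplus} we can fix $K$ such that
\begin{equation}\label{eq:E2}
\sum_{x=2}^K\big(\omega_x(0)-\eta_x(0)\big)+Q^\omega(t)-Q^{\eta}(t)\ge i_0+2+2\vartheta t\qquad\text{for all }t\ge0
\end{equation}
with probability at least $\frac56$. Since $\rho_2>\rho_1$, we can then fix $K'>K$ such that
\begin{equation}\label{eq:E3}
\sum_{K<y\le x}\omega_y(0)\ge\rho_1x\qquad\text{for all }x>K'
\end{equation}
with probability at least $\frac56$. From now on we work on the event, of probability at least $\frac12$, on which \eqref{eq:E1}--\eqref{eq:E3} hold and $Q^\eta(t)/t\to f(\kappa)$.

\textbf{The boundary is shielded:} Let $\tau$ be the first time at which a coloured particle occupies site $2$. Before $\tau$, all absent labels are uncoloured. Let $\eta^+$ consist of the particles of $\eta^-$ and the coloured particles. Rank the possible contents of a site in the order: particle of $\eta^-$, coloured particle, uncoloured surplus particle, hole of $\omega$. A ring of a bond $x\ge2$ places the content of higher rank on the side to which the clock points. So $\eta^+$ obeys these clocks. Before $\tau$ it agrees with $\eta^-$ on the sites $1$ and $2$, and $h^-_x-h^+_x$ is the number of coloured particles in $[2,x]$.

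Consider any half-line process $(\sigma',\eta')$ that starts with the same pattern of length $K$ as $(\sigma,\eta)$ and satisfies
\begin{equation}\label{eq:sandwich}
h^+_x\le h'_x\le h^-_x\qquad\text{for all }x\ge1
\end{equation}
at time $0$. We claim that \eqref{eq:sandwich} and $(\sigma',\eta'_1)=(\sigma^-,\eta^-_1)$ hold up to and including time $\tau$. Indeed, before $\tau$ the bounds in \eqref{eq:sandwich} coincide for $x=1,2$. Thus $\eta'_2=\eta^-_2$, and rings of the device or of bond $1$ act on all three configurations in the same way. All other rings preserve \eqref{eq:sandwich} by \eqref{eq:max}.

At time $0$, \eqref{eq:sandwich} says that $0\le\sum_{K<y\le x}\eta'_y\le\sum_{K<y\le x}\omega_y$ for all $x$. This holds for $\eta'=\eta$. Hence $Q^{\eta^-}=Q^\eta$ up to time $\tau$, and \eqref{eq:E2} gives $n(t)\ge i_0+2+2\vartheta t$ for $t\le\tau$. Now let a coloured particle with label $i$ occupy site $x$ at a time $t\le\tau$. Then $i\le1-n(t)+(x-2)$, and \eqref{eq:E1} yields
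\[
x\ge i+n(t)+1>3+\vartheta t .
\]
Therefore $\tau=\infty$, and the bounds in \eqref{eq:sandwich} coincide on $[1,2+\vartheta t]$ at all times.

Let $P$ be the initial pattern of $(\sigma,\eta)$. By \eqref{eq:E3}, every state in $\mathcal T(P,K',\rho_1)$ satisfies \eqref{eq:sandwich} at time $0$. So all processes started there agree with $(\sigma,\eta)$ on the device and on $[1,2+\vartheta t]$, and they have the same current. The initial state is independent of the clocks. By Fubini's theorem, there is a pattern with $\nu(P)>0$ for which this happens with probability at least $\frac12$.
\end{proof}

Next we show that the set $\mathcal T$ can be reached. A \emph{move} is a transition of positive rate. For $\rho<1$ and $M>0$ we use the compact set of states
\[
B(\rho,M)=\Big\{(\sigma,\eta):\ \sum_{y=1}^x\eta_y\le\rho x+M\ \text{ for all }x\ge1\Big\}.
\]

\begin{lemma}\label{lem:steer}
Let $\nu$, $\rho_1$, $P$ and $\mathcal T$ be as in Lemma \ref{lem:nucleus}, and let $K$ be the length of $P$.
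\begin{itemize}
\item[(a)] There is $m_0$ such that $P$ can be produced by finitely many moves from every state with infinitely many holes and at least $m_0$ particles beyond $K$.
\item[(b)] Let $\rho<\rho_1$, and suppose that $P$ can be produced by finitely many moves from $X\in B(\rho,M)$. Then the probability of being in $\mathcal T$ at time $1$ is bounded away from zero for initial states in a neighbourhood of $X$ in $B(\rho,M)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A pattern can change by a move inside $[1,K]$ or of the device, by emptying site $K$, and, if $q>0$, by filling site $K$. These changes define a finite directed graph. Any path in it can be realised by moves, provided that there are infinitely many holes and at least as many particles beyond $K$ as the path has fillings. Indeed, jumps to the right vacate site $K+1$ when needed, and jumps to the left bring the nearest particle there.

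By (A), the pattern $P_*=(\sigma_*,0,\dots,0)$ can be reached from every pattern without fillings. Let $\mathcal C$ be the set of patterns that can be reached from $P_*$. The process never leaves $\mathcal C$. From $\nu$-almost every state it enters $\mathcal C$ by time $1$ with positive probability. Stationarity forces $\nu(\mathcal C)=1$. So $P\in\mathcal C$, and we let $m_0$ be the number of fillings on a path from $P_*$ to $P$.

(b) Suppose that $m$ moves produce $P$. They raise each sum $\sum_{y\le x}\eta_y$ by at most $m$. Let $2\eps=\rho_1-\rho$ and choose $K''\ge K'$ with $M+m\le\eps K''$. Finitely many further jumps to the right, all beyond $K$, empty $(K,K'']$ and raise none of these sums. All moves on this list take place in some $[1,n]$ with $n\ge K''$. Consider the event that during $[0,1]$ the clocks of the device and of the bonds $1,\dots,n$ ring exactly according to the list, and that each bond $x>n$ rings at most $\eps x$ times. It has positive probability. On this event every state of $B(\rho,M)$ that shares its pattern of length $n$ with $X$ is carried into $\mathcal T$.
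\end{proof}

\begin{thm}[Effective Density]\label{thm:density}
Under every $\nu\in\mathcal I$ the density exists almost surely and belongs to $\{\lambda\}\cup[1-\lambda,1]$.
\end{thm}

\begin{proof}
We may assume that $\nu$ is ergodic. By Proposition \ref{prop:dich} its density is $\kappa$ or $1-\kappa$, where $f(\kappa)=j(\nu)\le J$ and hence $\kappa\le\lambda$. We have to exclude that the density is $\kappa<\lambda$.

In that case let $\nu'$ be ergodic with current $J$. Its density is $\lambda$ or $1-\lambda$, so almost surely there are infinitely many particles and holes. Choose $1-\lambda<\rho<\rho_1<1-\kappa$, and take $\mathcal T$ from Lemma \ref{lem:nucleus} for $\nu$. Then $\nu'$-almost every state lies in some $B(\rho,M)$. By Lemma \ref{lem:steer}, the process started from $\nu'$ is in $\mathcal T$ at time $1$ with positive probability. By Lemma \ref{lem:nucleus}, it satisfies $Q(t)/t\to f(\kappa)<J$ with positive probability. This contradicts the ergodic theorem.
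\end{proof}

\begin{rem}
The theorem relies on fluctuations and fails in the mean-field approximation. Let particles enter a vacant first site at rate $\frac1{16}+3\eta_2\eta_3$. The closure used in \cite{BP} leads to the Robin condition $j=(\frac1{16}+3\rho^2)(1-\rho)$. On the half-line, both constants $\frac1{12}$ and $\frac14$ are then stationary solutions. The particle system admits at most one stationary density below $\frac12$.
\end{rem}

\subsection{Boundary Estimates and Long-Time Behaviour}

We now turn Theorem \ref{thm:density} into estimates for non-stationary processes.

\begin{lemma}\label{lem:bdry}
For each $N$, let $h^N$ be the height function of the interval process on $\{1,\dots,N\}$, or of the half-line process, with any initial law. Almost surely the following holds for all rational $0\le s<t$.
\begin{itemize}
\item[(a)] Every limit point of the occupation measures of $(\sigma,\eta)$ over $[Ns,Nt]$ belongs to $\mathcal I$, and
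$\limsup_NN^{-1}\big(h_1^N(Nt)-h_1^N(Ns)\big)\le J(t-s)$.
\item[(b)] Let $k\in[0,\lambda)$ be rational, $d=h^N-\bar h^k$, and let $n_N<N$ tend to infinity. The number of rings of bond $1$ in $[0,Nt]$ immediately before which $d_1=\min_{1\le x\le n_N}d_x$ is $o(N)$.
\end{itemize}
Here finite configurations are extended by zeros, and $J,\lambda$ refer to the left device.
\end{lemma}

\begin{proof}
All martingales below have bounded jumps that occur at a bounded rate. At time $Nt$ their fourth moments are $O(N^2)$. By the Borel--Cantelli lemma they are almost surely $o(N)$. Only countably many families of them are used.

(a) Let $F$ be the indicator of a pattern. For large $N$ the generator acts on $F$ as $\mathcal L$ does. Dynkin's formula shows that the time average of $\mathcal LF$ tends to zero. So all limit points are stationary. Up to a martingale, the increment of $h^N_1$ is the time integral of the integrand in \eqref{eq:capacity}. This gives the bound.

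(b) It suffices to consider a subsequence along which the occupation measures over $[0,Nt]$ converge to some $\nu\in\mathcal I$. Fix $k<k'<\lambda$ and $K\ge2$. For large $N$, each ring in question is preceded by $d_1\le d_K$, that is, by $\sum_{x=2}^K\eta_x\le\sum_{x=2}^K\zeta^k_x$. Then $\sum_{x=2}^K\eta_x\le k'K$ or $\sum_{x=2}^K\zeta^k_x>k'K$. Up to a martingale, the number of rings preceded by either event is $p+q$ times the time spent in that event. The upper limit of the number of rings divided by $N$ is therefore at most
\[
(p+q)\,t\,\Big[\nu\Big(\sum_{x=2}^K\eta_x\le k'K\Big)+\mathbb P\Big(\sum_{x=2}^K\zeta^k_x>k'K\Big)\Big].
\]
By Theorem \ref{thm:density} the density is at least $\lambda$ under $\nu$. Hence both terms vanish as $K\to\infty$.
\end{proof}

The next theorem identifies $J$ as the current that the device injects into an initially empty lattice.

\begin{thm}[Long-Time Behaviour]\label{thm:ergodic}
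Start the half-line process from a state of upper density less than $1-\lambda$. Then $Q(t)/t\to J$ almost surely. If $0<\lambda<\frac12$, there is exactly one $\nu_*\in\mathcal I$ with density $\lambda$, and the law of the process converges weakly to $\nu_*$.
\end{thm}

\begin{proof}
Lemma \ref{lem:bdry}(a) gives $\limsup Q(t)/t\le J$. Lemmas \ref{lem:bulk} and \ref{lem:HL} give $\liminf Q(t)/t\ge0$, which settles the case $\lambda=0$. Otherwise let $k<1-\lambda$ be rational and larger than the initial upper density. Put $d=h-\bar h^k$ and $m(t)=\inf_{x\ge1}d_x(t)$. Then $m(0)$ is finite. By \eqref{eq:max}, $m$ can decrease only by one at a time, and only at a ring of bond $1$ preceded by $d_1=m$. If $\lambda=\frac12$, Lemma \ref{lem:bdry}(b) yields $d_1(t)\ge-o(t)$. So $\liminf Q(t)/t\ge f(k)$, and we let $k\uparrow\frac12$.

Now let $0<\lambda<\frac12$. We take $k>\lambda$ and fix $k<\rho<\rho_1<1-\lambda$.

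\textbf{Recurrence:} We have $m(t)\le d_1(t)\le(J-f(k))t+o(t)$. So at least $(f(k)-J)t-o(t)$ rings of bond $1$ up to time $t$ are preceded by $d_1=m$. Consequently $d_1=m$ during an asymptotic fraction of time at least $c_1=(f(k)-J)/(p+q)>0$. At these times $\sum_{y=2}^x\eta_y\le\sum_{y=2}^x\zeta^k_y$ for all $x$. For large $M$, the bounds $1+\sum_{y=2}^x\zeta^k_y\le\rho x+M$ hold for all $x$ during a fraction of time greater than $1-c_1/2$. Hence the process almost surely spends a fraction at least $c_1/2$ of its time in $B=B(\rho,M)$.

Since $B$ is closed, a limit point of the occupation measures is a stationary measure that charges $B$. By Theorem \ref{thm:density}, it has an ergodic component $\nu_*$ of density $\lambda$. We enlarge $M$ so that $\nu_*(B)>1-c_1/2$. Under any coupling, our process and the one started from $\nu_*$ then lie in $B$ simultaneously at arbitrarily late times.

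\textbf{Coupling:} Take $P$ and $\mathcal T$ from Lemma \ref{lem:nucleus} for $\nu_*$. Starting from $(\sigma_*,0)$, the device can create a particle by its own moves. Otherwise there would be a stationary measure with empty lattice, which Theorem \ref{thm:density} excludes. By returning repeatedly to $P_*$, we can therefore place any number of particles beyond $K$. So $P$ can be produced from every state of $B$. By Lemma \ref{lem:steer}(b) and compactness, the probability of passing from $B$ to $\mathcal T$ in one unit of time is at least some $c_2>0$.

Run the two processes with independent clocks until both are in $B$, and then for one more unit of time. If both are now in $\mathcal T$, use common clocks for as long as they agree in the sense of Lemma \ref{lem:nucleus}. If either step fails, start again. Each attempt lasts forever with conditional probability at least $c_2^2/2$, so almost surely one of them does. Thus the two processes eventually agree on the device and on every finite set of sites. This proves both limits. Starting from any stationary measure of density $\lambda$ gives the uniqueness.
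\end{proof}

\section{Asymptotic Flow in an Interval}\label{sec:interval}

We call a bulk solution $u$ with $I=[0,1]$ \emph{admissible at $x=0$} if it has the following two properties.
\begin{itemize}
\item[(B1)] The function $t\mapsto u(0,t)-J_-t$ is non-increasing.
\item[(B2)] For $0\le k<\lambda_-$, $0<r<1$ and $s<t$,
\[
(u-\ell_k)(0,t)\ge\min_\Gamma(u-\ell_k),\qquad\Gamma=\big([0,r]\times\{s\}\big)\cup\big(\{r\}\times[s,t]\big).
\]
\end{itemize}
Up to an additive constant, the transformation $\eta\mapsto\tilde\eta$ corresponds to $\tilde u(x,t)=u(1-x,t)-x$. It preserves bulk solutions and \eqref{eq:sub}. We call $u$ \emph{admissible at $x=1$} if $\tilde u$ satisfies (B1) and (B2) with $J_+$ and $\lambda_+$. In particular, (B1) at $x=1$ says that $u(1,t)-J_+t$ is non-increasing. We call $u$ \emph{admissible} if it is admissible at both ends.

All these conditions are preserved by locally uniform limits. Hence the set $\mathcal A$ of admissible functions on $[0,1]\times[0,\infty)$ with $u(0,0)=0$ is compact. Distances below refer to a metric for locally uniform convergence.

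\begin{lemma}\label{lem:adm}
For arbitrary initial laws, the rescaled heights $u_N$ of the interval processes satisfy ${\rm dist}(u_N,\mathcal A)\to0$ in probability.
\end{lemma}

\begin{proof}
Almost surely every limit $u$ is a bulk solution that satisfies (B1), by Lemmas \ref{lem:bulk} and \ref{lem:bdry}(a). It suffices to check (B2) for rational parameters. Let $d=h^N-\bar h^k$ and $n_N=\lfloor rN\rfloor$. Let $m_N$ be the smallest of the values $d_x(Ns)$, $1\le x\le n_N$, and $d_{n_N}(t')$, $Ns\le t'\le Nt$. Consider
\[
\min\Big\{m_N,\ \min_{1\le x\le n_N}d_x\Big\}
\]
during $[Ns,Nt]$. It starts at $m_N$. By \eqref{eq:max}, it can decrease only at the rings counted in Lemma \ref{lem:bdry}(b), and then only by one. Hence $d_1(Nt)\ge m_N-o(N)$, which gives (B2).

So the distance from $u_N$ to the compact set of normalised functions that are admissible at $x=0$ tends to zero in probability. By symmetry the same holds at $x=1$. By compactness it holds for the intersection $\mathcal A$ of the two sets.
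\end{proof}

\subsection{The Hydrodynamic Limit}

\begin{prop}\label{prop:comp}
Let $u$ be admissible on $[0,1]\times[s_0,s_1]$. Let $v$ be continuous, satisfy \eqref{eq:sub}, and satisfy $v\le u$ at time $s_0$. At each of the two ends, assume that $v\le u$ at all times or that $v$ satisfies (B1). Then $v\le u$.
\end{prop}

\begin{proof}
Otherwise, for a small $\eps>0$, the function $u-v+\eps(t-s_0)$ has a negative minimum at a point $(x_0,t_0)$ with $t_0>s_0$. For all $y$ and all $s<t_0$ it follows that
\begin{equation}\label{eq:strict}
u(x_0,t_0)-u(y,s)\le v(x_0,t_0)-v(y,s)-\eps(t_0-s)<c(x_0-y,t_0-s).
\end{equation}
Thus $(x_0,t_0)$ has no foot, and $x_0$ is an endpoint. By symmetry let $x_0=0$. Since $v>u$ at $(0,t_0)$, the function $v$ satisfies (B1) at this end. So
\[
u(0,t_0)-u(0,s)\le(J_--\eps)(t_0-s)\qquad\text{for }s\le t_0 .
\]
As $\partial_tu\ge0$, we can write $J_--\eps=f(k)$ with $0\le k<\lambda_-$.

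If $x>0$, $t\le t_0$, and $(x,t)$ is close to $(0,t_0)$, then its feet lie on $\{y=0\}$. Indeed, feet on $\{s=s_0\}$ or on $\{y=1\}$ would accumulate at a point with $s<t_0$ that violates \eqref{eq:strict}. With a foot $(0,s)$ we obtain
\[
u(x,t)=u(0,s)+c(x,t-s)\ge u(0,t_0)-f(k)(t_0-s)+\ell_k(x,t-s)=u(0,t_0)+\ell_k(x,t-t_0).
\]
For $k<k'<\lambda_-$ and all $(x,t)$ near $(0,t_0)$ with $t\le t_0$, this gives
\[
(u-\ell_{k'})(x,t)-(u-\ell_{k'})(0,t_0)\ge(k'-k)x+\big(f(k')-f(k)\big)(t_0-t).
\]
The right-hand side is positive except at $(0,t_0)$. This contradicts (B2).
\end{proof}

We recall two facts about \eqref{eq:burgers}. A bounded entropy solution in the open strip has strong traces at both ends, in the sense of $L^1_{\rm loc}$ in time \cite{Vas}. There is at most one entropy solution with given initial datum whose traces satisfy \eqref{eq:bln} \cite{BLN,Vas}.

\begin{thm}[Hydrodynamic Limit]\label{thm:hydro}
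Let both devices satisfy (A), and let $\rho_0:[0,1]\to[0,1]$ be measurable. Assume that $N^{-1}\sum_x\varphi(x/N)\eta_x(0)\to\int_0^1\varphi\rho_0\d x$ in probability for every $\varphi\in C([0,1])$. Then, for every such $\varphi$ and every $T>0$,
\[
\sup_{0\le t\le T}\Big|\frac1N\sum_{x=1}^N\varphi(x/N)\,\eta_x(Nt)-\int_0^1\varphi(x)\rho(x,t)\d x\Big|\to0\qquad\text{in probability,}
\]
where $\rho$ is the entropy solution of \eqref{eq:burgers}--\eqref{eq:bln} with initial datum $\rho_0$.
\end{thm}

\begin{proof}
\textbf{Convergence:} By assumption, $u_N(x,0)\to-\int_0^x\rho_0$ uniformly in probability. Lemma \ref{lem:adm} and compactness show that some $u\in\mathcal A$ has this initial datum. It is unique by Proposition \ref{prop:comp}. Hence $u_N\to u$ in probability. Summation by parts gives the assertion with $\rho=-\partial_xu$, first for $\varphi\in C^1$ and then by approximation.

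\textbf{Identification:} Away from the ends, $u$ is locally given by the Hopf--Lax formula \eqref{eq:HL}. So $\rho$ is an entropy solution with initial datum $\rho_0$ \cite[Section 3.4]{Evans}. Let $r(t)$ be its strong trace at $x=0$. By Fubini's theorem and the continuity of translations in $L^1$, there is a sequence $\eps\to0$ along which
\[
\eps^{-2}\int_0^\eps\int_{t_0-\eps}^{t_0}|\rho(x,t)-r(t_0)|\d t\d x\to0\qquad\text{for almost every }t_0>0 .
\]
For such $t_0$, the functions $\eps^{-1}\big(u(\eps x,t_0+\eps t)-u(0,t_0)\big)$ converge uniformly to $\ell_{r(t_0)}$ on $[0,1]\times[-1,0]$. The limit inherits (B1) and (B2). Property (B1) gives $f(r(t_0))\le f(\lambda_-)$. If $r(t_0)<k<\lambda_-$, then $\ell_{r(t_0)}-\ell_k$ has a strict minimum at the origin, which violates (B2). Hence $r(t_0)\ge\lambda_-$. Together, these two inequalities are the first condition in \eqref{eq:bln}. The second follows by symmetry.
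\end{proof}

\subsection{The Stationary Phases}

\begin{thm}[Phase Diagram]\label{thm:phases}
Let $\pi_N$ be any stationary laws of the interval processes. Their mean currents converge to $\min\{J_-,J_+\}$. Under $\pi_N$, the empirical density converges weakly, in probability, to the constant
\begin{itemize}
\item $\lambda_-$, if $J_-<J_+$ (influx-limited phase),
\item $1-\lambda_+$, if $J_+<J_-$ (outflux-limited phase),
\item $\frac12$, if $J_-=J_+=\frac14$ (maximal current phase).
\end{itemize}
If $J_-=J_+<\frac14$, it approaches in probability the set of step profiles that equal $\lambda_-$ on $(0,y)$ and $1-\lambda_-$ on $(y,1)$ for some $y\in[0,1]$.
\end{thm}

\begin{proof}
By symmetry let $J:=J_-\le J_+$, and write $\lambda=\lambda_-$. Let $u$ be admissible. Proposition \ref{prop:comp} with $v(x,t)=u(0,s)-1+\ell_\lambda(x,t-s)$, together with (B1), gives
\begin{equation}\label{eq:current}
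J(t-s)-1\le u(0,t)-u(0,s)\le J(t-s)\qquad\text{for }s\le t.
\end{equation}
Under $\pi_N$ the mean current equals $\mathbb E[u_N(0,T)-u_N(0,0)]/T$ for every $T$. These random variables are bounded in $L^2$ uniformly in $N$. Lemma \ref{lem:adm} and \eqref{eq:current}, with $T\to\infty$, prove the first claim.

\textbf{Admissible functions defined for all times:} Let $u$ be admissible on $[0,1]\times\RR$. By \eqref{eq:current}, $(u-\ell_\lambda)(0,t)$ increases to a finite limit $A_-$ as $t\to-\infty$. If $J_+=J$, then $(u-\ell_{1-\lambda})(1,t)$ likewise increases to a finite limit $A_+$. If $J_+>J$, we put $A_+=\infty$. We claim that
\begin{equation}\label{eq:eternal}
u=v:=\min\{A_-+\ell_\lambda,\ A_++\ell_{1-\lambda}\}.
\end{equation}
The inequality $u\le v$ follows from \eqref{eq:sub} and \eqref{eq:inf}. The function $v$ satisfies \eqref{eq:sub}, and it satisfies (B1) at both ends. By Proposition \ref{prop:comp} it is enough to show, for each $\eps>0$, that $u\ge v-\eps$ at all sufficiently negative times.

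If $J=\frac14$, then \eqref{eq:sub} gives, for $\tau\ge1$,
\[
(u-\ell_{1/2})(x,t)\ge(u-\ell_{1/2})(0,t+\tau)-\frac1{4\tau}.
\]
We choose first $\tau$ and then $-t$ large.

If $J<\frac14$, let $k=\lambda_+$ in the case $J_+>J$, and $k=\frac12$ in the case $J_+=J$. Then $f(k)>J$. Choose $t_\eps$ such that for $t\le t_\eps$ we have $u\ge v-\eps$ at $x=0$, and also at $x=1$ if $J_+=J$. For $C\in\RR$, the function $v_C=\min\{v-\eps,\ell_k+C\}$ satisfies \eqref{eq:sub}. If $J_+>J$, it satisfies (B1) at $x=1$. Since $f(k)>J$ and $u-Jt$ is bounded, $v_C\le u$ at all sufficiently negative times. Proposition \ref{prop:comp} gives $v_C\le u$ for all $t\le t_\eps$. Letting $C\to\infty$ completes the proof of \eqref{eq:eternal}.

\textbf{Conclusion:} The profiles $-\partial_xv$ are among those listed in the theorem for the given $J_\pm$. Let $u^n\in\mathcal A$ and $T_n\to\infty$. Every limit of $u^n(\cdot,T_n+\cdot)-u^n(0,T_n)$ is admissible for all times, and so has the form \eqref{eq:eternal}. Hence, for large $T$ and uniformly in $u\in\mathcal A$, the profile $-\partial_xu(\cdot,T)$ is weakly close to one of the listed profiles. The configuration at time $NT$ has law $\pi_N$, so Lemma \ref{lem:adm} completes the proof.
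\end{proof}

\subsection{Explicit Effective Densities}

\begin{cor}
Let particles enter at site $1$ with rate $\alpha$ and leave there with rate $\gamma$. Let them leave at site $N$ with rate $\beta$ and enter there with rate $\delta$. For all $\alpha,\beta,\gamma,\delta\ge0$, Theorems \ref{thm:hydro} and \ref{thm:phases} hold with $\lambda_-=\Lambda(\alpha,\gamma)$ and $\lambda_+=\Lambda(\beta,\delta)$, where
\[
\Lambda(\alpha,\gamma)=\frac12\min\Big\{1,\ 1+\alpha+\gamma-\sqrt{(1+\alpha+\gamma)^2-4\alpha}\Big\}.
\]
\end{cor}

\begin{proof}
It suffices to treat the left end. Let $\nu_k$ be the Bernoulli measure on $\{0,1\}^\NN$ and let $F$ be local. Let $DF$ be the difference of the values of $F$ at $\eta_1=1$ and at $\eta_1=0$. Bond $x$ contributes $\int(\eta_{x+1}-\eta_x)F\d\nu_k$ to $\int\mathcal LF\d\nu_k$. These terms add up to $\int(k-\eta_1)F\d\nu_k=-f(k)\int DF\d\nu_k$. Thus
\[
\int\mathcal LF\d\nu_k=\big(\alpha(1-k)-\gamma k-f(k)\big)\int DF\d\nu_k .
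\]
If $\alpha\le\gamma+\frac12$, the smaller root of the prefactor is $k=\Lambda(\alpha,\gamma)\le\frac12$. Then $\nu_k\in\mathcal I$, and Theorem \ref{thm:density} forces $\lambda=k$.

If $\alpha>\gamma+\frac12$, then $\Lambda(\alpha,\gamma)=\frac12$. We compare with the process whose entry rate is $\gamma+\frac12$, and start both from the same configuration with law $\nu_{1/2}$. If the slower entry clock is a thinning of the faster one, the two processes remain ordered. The difference of their currents $Q(t)$ is the number of additional particles beyond site $1$, which is nonnegative. The smaller process is stationary with current $\frac14$. Lemma \ref{lem:bdry}(a) gives $J=\frac14$.
\end{proof}

For $\gamma=\delta=0$ we find $\lambda_-=\min\{\alpha,\frac12\}$ and $\lambda_+=\min\{\beta,\frac12\}$ for every asymmetry. These are the thresholds of the continuum model in \cite{BP}.

\section{Summary \& Outlook}

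For the nearest-neighbour ASEP, a finite boundary device with property (A) enters the macroscopic description only through its capacity. The two capacities determine the boundary conditions of the hydrodynamic equation and the stationary phase. In particular, such a device cannot produce hysteresis on the Euler scale, even if its mean-field approximation has several low-density states.

We have no closed formula for the capacity of a general device, although Theorem \ref{thm:ergodic} shows that it can be measured along a single trajectory. We have not determined the law of the shock position when $J_-=J_+<\frac14$. Nearest-neighbour jumps in the bulk are used twice, in the maximum principle \eqref{eq:max} and in the ordering of the surplus particles. Longer jumps, higher dimensions and several species would require a substitute for both.

\begin{thebibliography}{99}

\bibitem{Bah} C.~Bahadoran. Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries. \emph{Comm. Math. Phys.} 310 (2012), 1--24.

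\bibitem{BalSep} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010), 1237--1265.

\bibitem{BLN} C.~Bardos, A.-Y. le Roux and J.-C. N\'ed\'elec. First order quasilinear equations with boundary conditions. \emph{Comm. Partial Differential Equations} 4 (1979), 1017--1034.

\bibitem{BarSou} G.~Barles and P.~E. Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.} 4 (1991), 271--283.

\bibitem{BP} M.~Burger and J.-F. Pietschmann. Flow characteristics in a crowded transport model. arXiv:1502.02715 (2015).

\bibitem{CL} M.~G. Crandall and P.-L. Lions. Viscosity solutions of Hamilton--Jacobi equations. \emph{Trans. Amer. Math. Soc.} 277 (1983), 1--42.

\bibitem{DMOX} A.~De Masi, S.~Marchesani, S.~Olla and L.~Xu. Quasi-static limit for the asymmetric simple exclusion. \emph{Probab. Theory Related Fields} 183 (2022).

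\bibitem{DEHP} B.~Derrida, M.~R. Evans, V.~Hakim and V.~Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993), 1493--1517.

\bibitem{ELX} C.~Erignoux, C.~Landim and T.~Xu. Stationary states of boundary driven exclusion processes with nonreversible boundary dynamics. \emph{J. Stat. Phys.} 171 (2018), 599--631.

\bibitem{Evans} L.~C. Evans. \emph{Partial Differential Equations}. American Mathematical Society, 1998.

\bibitem{FKS} P.~A. Ferrari, C.~Kipnis and E.~Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.} 19 (1991), 226--244.

\bibitem{Gro} S.~Gro{\ss}kinsky. \emph{Phase transitions in nonequilibrium stochastic particle systems with local conservation laws}. PhD thesis, TU M\"unchen, 2004.

\bibitem{IM} C.~Imbert and R.~Monneau. Flux-limited solutions for quasi-convex Hamilton--Jacobi equations on networks. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 357--448.

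\bibitem{Krug} J.~Krug. Boundary-induced phase transitions in driven diffusive systems. \emph{Phys. Rev. Lett.} 67 (1991), 1882--1885.

\bibitem{Lig75} T.~M. Liggett. Ergodic theorems for the asymmetric simple exclusion process. \emph{Trans. Amer. Math. Soc.} 213 (1975), 237--261.

\bibitem{Lig76} T.~M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976), 339--356.

\bibitem{Lig85} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{PS} V.~Popkov and G.~M. Sch\"utz. Steady-state selection in driven diffusive systems with open boundaries. \emph{Europhys. Lett.} 48 (1999), 257--263.

\bibitem{Rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\ZZ^d$. \emph{Comm. Math. Phys.} 140 (1991), 417--448.

\bibitem{SY} D.~Schmid and Z.~Yang. Sharp approximations for the stationary measures of the open ASEP I: The shock region. arXiv:2610.37639 (2026).

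\bibitem{Son} N.~Sonigo. Semi-infinite TASEP with a complex boundary mechanism. \emph{J. Stat. Phys.} 136 (2009), 1069--1094.

\bibitem{USW} M.~Uchiyama, T.~Sasamoto and M.~Wadati. Asymmetric simple exclusion process with open boundaries and Askey--Wilson polynomials. \emph{J. Phys. A} 37 (2004), 4985--5002.

\bibitem{Vas} A.~Vasseur. Strong traces for solutions of multidimensional scalar conservation laws. \emph{Arch. Ration. Mech. Anal.} 160 (2001), 181--193.

\bibitem{Xu1} L.~Xu. Hydrodynamics for one-dimensional ASEP in contact with a class of reservoirs. \emph{J. Stat. Phys.} 189 (2022).

\bibitem{Xu2} L.~Xu. Hydrodynamic limit for asymmetric simple exclusion with accelerated boundaries. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).

\end{thebibliography}

\end{document}
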